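\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\st}[1]{\medskip\noindent{\bf #1}}
\newcommand{\qed}{\hfill$\square$}

\begin{document}
\begin{center}
{\bf\Large Finite generation of the Poisson center and semi-center of a Lie algebra and Hilbert's fourteenth problem}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\st{Abstract.}
Consider a finite dimensional Lie algebra $\g$ in characteristic zero whose Poisson semi-center has transcendence degree $d$. We prove that its Poisson center and semi-center are finitely generated whenever the common zero set of the semi-invariants of positive degree has codimension at least $d-1$. This is automatic for $d\le 3$, and the semi-center is then Gorenstein. For a nilpotent Lie algebra of index three the center is a complete intersection. These bounds are sharp: we construct a nilpotent Lie algebra of index four whose center is not finitely generated.

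The same result extends Zariski's finiteness theorem from transcendence degree two to three for linear actions of connected groups without characters. Consequently, Hilbert's fourteenth problem has a positive answer for all linear groups in dimension at most five, and for all locally nilpotent derivations in four variables that are homogeneous for positive weights.

\section*{1. Introduction}

Throughout, $k$ is an algebraically closed field of characteristic zero and $\g$ is a Lie algebra of finite dimension over $k$. By theorems of Duflo [Du] and Rentschler--Vergne [RV], the center $Z(U(\g))$ and the semi-center $Sz(U(\g))$ of the enveloping algebra are isomorphic to the Poisson center $Y(\g)$ and the semi-center $Sy(\g)$ of the symmetric algebra $S(\g)$. We work with the latter two algebras.

Ooms asked when these algebras are polynomial. He showed that $Y(\g)$ is polynomial if $\g$ is nilpotent of index $i(\g)\le2$ [O, Theorem 45]. In index three this fails already in dimension five. For large index $Y(\g)$ need not even be finitely generated, as Dixmier [Di, 4.9.20] deduced from Nagata's counterexample to Hilbert's fourteenth problem. This leads to two questions.
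\begin{itemize}
\item[1)] Up to which index is $Y(\g)$ always finitely generated, and what takes the place of polynomiality?
\item[2)] Up to which transcendence degree is the algebra of invariants of a linear group always finitely generated?
\end{itemize}
Zariski [Z] proved that $L\cap k[x_1,\dots,x_n]$ is finitely generated for any subfield $L$ of $k(x_1,\dots,x_n)$ of transcendence degree at most two. In transcendence degree three this is false for general subfields [Ku], and also for linear groups having characters (Example 18). The essential case, however, is that of connected groups without characters, such as unipotent groups. Their invariants form a factorially closed subalgebra (see 2.2). Here transcendence degree three has, to our knowledge, remained open. We settle it by means of a criterion valid in every transcendence degree.

\st{Theorem 6.} (Short version) Let $A$ be a graded, factorially closed subalgebra of a polynomial algebra with positive weights, and put $d=\trdeg_kA$. If the null cone of $A$ has codimension at least $d-1$, then $A$ is finitely generated.

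\medskip
The proof is short and constructive. Its hypothesis always holds for $d\le3$ (Corollary 7), and $A$ is then Gorenstein (Theorem 10). In section 4 we apply this to Lie algebras. Write $\g_\Lambda$ for the canonical truncation of $\g$.

\st{Theorem 11.} (Short version) If $i(\g_\Lambda)\le3$, then $Z(U(\g))$ and $Sz(U(\g))$ are finitely generated and $Sz(U(\g))$ is Gorenstein.

\medskip
In index three we also extend the sum rule of Ooms--Van den Bergh [OV] and Joseph--Shafrir [JS] to the non-polynomial case, and we bound the degrees of the generators (Corollary 12). For nilpotent Lie algebras more can be said.

\st{Theorem 13.} (Short version) If $\g$ is nilpotent of index three, then $Z(U(\g))$ is a complete intersection.

\medskip
Section 5 shows that neither the index three nor the codimension $d-1$ can be improved.

\st{Theorem 17.} For each $d\ge4$ there is a nilpotent Lie algebra of index $d$ and dimension $d+18$ whose null cone has codimension $d-2$ and whose Poisson center is not finitely generated.

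\medskip
Thus, for nilpotent Lie algebras, the center is polynomial in index at most two, a complete intersection in index three, and possibly not finitely generated from index four on.

Section 6 contains the consequences for Hilbert's problem. For linear groups, the theorems of Zariski and Weitzenb\"ock give a positive answer in dimension at most four, and Freudenburg [F1] found a counterexample in dimension eleven. For locally nilpotent derivations the answer is positive in three variables and negative in five [DF]. In four variables it is positive if the kernel contains a variable [BD]. We add the following.

\st{Theorems 19 and 20.} (Short version) The algebra of invariants of any subgroup of $GL_n(k)$, $n\le5$, is finitely generated. So is the kernel of any locally nilpotent derivation of $k[x_1,\dots,x_4]$ that is homogeneous for some positive weights.

\medskip
The counterexample of [DF] is homogeneous for positive weights, so the second statement is optimal. For inhomogeneous derivations in four variables we obtain only a partial answer (Corollary 21).

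\section*{2. Preliminaries}

\st{2.1 The index and the semi-center}

Let $x_1,\dots,x_n$ be a basis of $\g$. The index $i(\g)$ is the corank of the structure matrix $([x_i,x_j])$ over the quotient field of $S(\g)$. We put $c(\g)=(n+i(\g))/2$. The fundamental semi-invariant $p_\g$ is the greatest common divisor of the Pfaffians of the principal submatrices of size $n-i(\g)$.

The algebra $Sy(\g)$ is spanned by the eigenvectors of $\ad\g$ in $S(\g)$, called semi-invariants, and $Y(\g)=S(\g)^\g$. A semi-invariant is proper if its weight is nonzero. The intersection of the kernels of the weights is $\g_\Lambda$. We write
$$d(\g)=\trdeg_kSy(\g).$$
By [O, Remark 2 and Theorem 4] we have $d(\g)\le i(\g_\Lambda)$. If $\g$ has no proper semi-invariants, for instance if its radical is nilpotent, then $Sy(\g)=Y(\g)$ and $d(\g)=i(\g)$.

\st{2.2 Factorially closed subalgebras}

A graded algebra will always be $\mathbb N$-graded with $k$ in degree zero. The ideal spanned by its homogeneous elements of positive degree is denoted by a subscript $+$. Variables of a graded polynomial algebra may have arbitrary positive weights.

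\st{Definition 1.} A subalgebra $A$ of a domain $B$ is factorially closed if $uv\in A\setminus\{0\}$, with $u,v\in B$, implies $u,v\in A$. If $B$ is graded and finitely generated and $A$ is a graded subalgebra, the null cone of $A$ is the zero set of $A_+$ in $\Spec B$. Its codimension is the height of $A_+B$.

\st{Lemma 2.} Let $B$ be a polynomial algebra and $A$ a factorially closed subalgebra.
\begin{itemize}
\item[(1)] $A$ is factorial. Its prime elements are the prime elements of $B$ that lie in $A$.
\item[(2)] If $u\in B$ is prime, then $uB\cap A$ equals $uA$ if $u\in A$, and $0$ otherwise.
\item[(3)] $A$ is algebraically closed in $B$.
\end{itemize}
Moreover, if a connected algebraic group $G$ without nontrivial characters acts rationally on $B$, then $B^G$ is factorially closed.

\st{Proof.} (1) and (2) are immediate. A nonzero $b\in B$ algebraic over $A$ divides the nonzero constant term of an equation of least degree, which gives (3). Finally, $G$ permutes the lines spanned by the prime factors of a nonzero invariant. Being connected it preserves each of them, and it acts on each by a character, hence trivially. \qed

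\medskip
For a connected linear algebraic group $G$, let $G_1$ be the subgroup generated by the unipotent radical and the commutator subgroup. It is connected, it has no nontrivial characters, and $G/G_1$ is a torus.

\st{Lemma 3.} $Sy(\g)$ is a graded, factorially closed subalgebra of $S(\g)$. If it is finitely generated, so is $Y(\g)$. If $\g$ is solvable, $Sy(\g)$ is the algebra of invariants of a unipotent linear group.

\st{Proof.} Let $G$ be the smallest algebraic subgroup of $\operatorname{Aut}\g$ whose Lie algebra contains $\ad\g$. It is connected, and it has the same eigenvectors and the same invariants in $S(\g)$ as $\ad\g$. Hence $Sy(\g)=S(\g)^{G_1}$, and $Y(\g)$ is the algebra of invariants of the torus $G/G_1$ in $Sy(\g)$. If $\g$ is solvable, then so is $G$, and $G_1$ is unipotent. \qed

\medskip
By the null cone of $\g$ we mean that of $Sy(\g)\subset S(\g)$.

\st{2.3 The $a$-invariant}

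Let $R$ be a finitely generated graded domain of dimension $r$, and put $\m=R_+$. Its $a$-invariant $a(R)$ is the top degree of $H^r_\m(R)$, and its canonical module $\omega_R$ is the graded dual of $H^r_\m(R)$; see [BH, 3.6 and 4.4]. For a graded complete intersection, $a(R)$ is the sum of the degrees of the relations minus the sum of the degrees of the generators.

If $R$ is normal, $\omega_R$ is the module of $r$-forms on the smooth locus of $\Spec R$, graded by $\deg df=\deg f$. If $R$ is factorial, this module is free. It is then generated by a homogeneous form $\eta$ of degree $-a(R)$, and $\omega_R\cong R(a(R))$.

\st{Lemma 4.} Let $R$ be a finitely generated, factorial, graded subalgebra of dimension three of a graded polynomial algebra $B$. Let $\pi:\Spec B\to\Spec R$ be the induced map.
\begin{itemize}
\item[(1)] Suppose that $R$ is regular at $uB\cap R$ for every prime element $u$ of $B$. Then $\pi^*\eta$ is a nonzero $3$-form with polynomial coefficients, and $a(R)\le-3$.
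\item[(2)] If $R$ is factorially closed, the hypothesis of (1) holds and the coefficients of $\pi^*\eta$ have no common factor.
\end{itemize}

\st{Proof.} (1) The inverse image of the singular locus contains no hypersurface. So $\pi^*\eta$ is regular in codimension one, hence everywhere. It is nonzero because $\pi$ is dominant and the characteristic is zero. A nonzero homogeneous polynomial $3$-form has degree at least three.

(2) By Lemma 2 the prime $uB\cap R$ has height at most one, and $R$ is normal. So (1) applies. It remains to see that $\pi$ is smooth at a general point of each hypersurface $u=0$. If $u\notin R$, this hypersurface dominates $\Spec R$ and generic smoothness applies to it. If $u\in R$, it dominates the divisor $u=0$ of $\Spec R$. The map between the two divisors is generically smooth and $u$ is a reduced equation of both, so again $\pi$ is smooth there. \qed

\medskip
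We also need the following result.

\st{Theorem 5.} [AEH, Theorem 4.1] Let $R$ be a factorial domain and $A$ a factorially closed $R$-subalgebra of $R[y_1,\dots,y_m]$ of transcendence degree one over $R$. Then $A$ is a polynomial algebra in one variable over $R$.

\section*{3. General results}

\st{3.1 A sufficient condition for finite generation}

\st{Theorem 6.} Let $B$ be a finitely generated graded domain and $A$ a factorial graded subalgebra of transcendence degree $d\ge1$. Assume that the null cone of $A$ has codimension at least $d-1$. Then $A$ is finitely generated.

More precisely, there are homogeneous $f_1,\dots,f_{d-1}\in A_+$ generating an ideal of height $d-1$ in $B$. For any such elements there is a homogeneous prime element $f$ of $A$ such that $A$ is a finite module over $k[f_1,\dots,f_{d-1},f]$.

\st{Proof.} Suppose that $f_1,\dots,f_i$ generate an ideal of height $i<d-1$ in $B$. Its minimal primes are homogeneous of height $i$, so none of them contains $A_+$. Homogeneous prime avoidance in $A$ provides $f_{i+1}\in A_+$ outside all of them. This proves the existence of $f_1,\dots,f_{d-1}$. Put $P=k[f_1,\dots,f_{d-1}]$ and $n=\dim B$.

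Choose homogeneous $h_1,\dots,h_{n-d+1}\in B$ forming a system of parameters of $B/(f_1,\dots,f_{d-1})$. Let $\p$ be a minimal prime of $(h_1,\dots,h_{n-d+1})$. It is homogeneous, and $\dim B/\p\ge d-1$ by Krull's theorem. The algebra $B/(\p+P_+B)$ is finite dimensional, so $B/\p$ is a finite $P$-module by the graded Nakayama lemma. It follows that $\dim B/\p=d-1$ and that $f_1,\dots,f_{d-1}$ are algebraically independent modulo $\p$. Since $P$ is noetherian, we obtain:
$$A/(\p\cap A)\ \text{ is a finite $P$-module and has transcendence degree } d-1. \eqno(\ast)$$

\st{Claim.} The ideal $\p\cap A$ is principal.

\medskip
By $(\ast)$ it is a nonzero homogeneous prime ideal. As $A$ is factorial, it contains a homogeneous prime element $f$. Recall that dividing a domain of finite transcendence degree by a nonzero prime ideal strictly lowers the transcendence degree. So the domain $A/fA$ has transcendence degree at most $d-1$. It maps onto $A/(\p\cap A)$, which has transcendence degree $d-1$. By the same fact this map is injective. Hence $\p\cap A=fA$.

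Now choose homogeneous $a_1,\dots,a_s\in A$ whose classes generate the $P$-module $A/fA$. Each homogeneous $a\in A$ can be written as $\sum p_ja_j+fa'$, with $p_j\in P$ and $a'\in A$ zero or homogeneous of smaller degree. Induction on the degree gives $A=\sum_jP[f]\,a_j$. \qed

\st{Corollary 7.} A graded, factorially closed subalgebra $A$ of a graded polynomial algebra $B$ is finitely generated if $\trdeg_kA\le3$.

\st{Proof.} By Lemma 2, $A$ is factorial, so it is generated by its homogeneous prime elements. If $\trdeg_kA\ge2$, two of them are not proportional. They remain prime in $B$, so they generate an ideal of height two. Thus Theorem 6 applies in transcendence degree two and three. In transcendence degree one its hypothesis is empty. \qed

\st{Remark 8.} Neither proof uses the characteristic. Theorem 6 is a partial substitute for Hilbert's theorem that the invariants of a reductive group are integral over any homogeneous invariants defining the null cone. For $d=3$, the element $f$ defines a complete curve on the surface attached to $A$. This recalls the criteria of Huneke [Hu] and Cutkosky [Cu] for symbolic Rees algebras, which ask for such a curve. Here the curve comes for free, by projection from $\Spec B$. For a geometric treatment of factorially closed subalgebras in transcendence degree two, see [GGH].

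\medskip
Lemmas 2 and 3 and Theorem 6 give at once:

\st{Corollary 9.} If the null cone of $\g$ has codimension at least $d(\g)-1$, then $Y(\g)$, $Sy(\g)$, $Z(U(\g))$ and $Sz(U(\g))$ are finitely generated.

\st{3.2 The Gorenstein property}

\st{Theorem 10.} A graded, factorially closed subalgebra $A$ of a graded polynomial algebra is Gorenstein if $\trdeg_kA\le3$.

\st{Proof.} The algebra $A$ is finitely generated and factorial. Hence $\omega_A$ is free, and it suffices to show that $A$ is Cohen--Macaulay. In dimension at most two this follows from normality. So let $\dim A=3$. By Lemma 4 we have $a:=a(A)<0$. After dividing all degrees in $A$ by their greatest common divisor, we may assume that this divisor is $1$. Put $\m=A_+$. Normality gives $H^0_\m(A)=H^1_\m(A)=0$, and we must show that $M=H^2_\m(A)$ vanishes.

(i) $M_j=0$ for $j<0$.

By Demazure's description of normal graded rings [De], [Wa], there is an ample $\mathbb Q$-Cartier $\mathbb Q$-divisor $D$ on the normal projective surface $X=\operatorname{Proj}A$ such that
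$$A_j=H^0(X,\mathcal O_X(\lfloor jD\rfloor)),\qquad M_j=H^1(X,\mathcal O_X(\lfloor jD\rfloor))\qquad(j\in\mathbb Z).$$
Let $\mu:\tilde X\to X$ be a resolution on which $\mu^*D$ has simple normal crossing support. Put $\mathcal L=\mathcal O_{\tilde X}(\lfloor j\mu^*D\rfloor)$. The pull-back of an effective $\mathbb Q$-Cartier divisor is effective, so $\mu_*\mathcal L=\mathcal O_X(\lfloor jD\rfloor)$. By the Leray spectral sequence $M_j$ embeds in $H^1(\tilde X,\mathcal L)$. For $j<0$ the divisor $-j\mu^*D$ is nef and big, and this group is zero by Kawamata--Viehweg vanishing [La, 9.1.18].

(ii) $\dim M_j=\dim M_{a-j}$ for all $j$.

Being normal, graded and of dimension three, $A$ is Cohen--Macaulay away from $\m$. So the graded dual $M^\vee$ has finite length. By local duality, the normalized graded dualizing complex $\mathcal D$ of $A$ has cohomology $\omega_A$ in degree $-3$, $M^\vee$ in degree $-2$, and no other. Moreover $H^i_\m(\mathcal D)=0$ for $i\ne0$. Taking local cohomology of the triangle $\omega_A[3]\to\mathcal D\to M^\vee[2]$ gives
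$$M^\vee\cong H^2_\m(\omega_A)\cong M(a),$$
which is (ii).

If $j\ge0$, then $a-j<0$. So (i) and (ii) together give $M=0$. \qed

\section*{4. Lie algebras with index at most three}

\st{Theorem 11.} Suppose that $d(\g)\le3$, as is the case if $i(\g_\Lambda)\le3$.
\begin{itemize}
\item[(1)] $Y(\g)$, $Sy(\g)$, $Z(U(\g))$ and $Sz(U(\g))$ are finitely generated.
\item[(2)] $Sy(\g)$ and $Sz(U(\g))$ are Gorenstein.
\item[(3)] If $\g$ has index three and no proper semi-invariants, then
$$-a(Y(\g))=c(\g)-\deg p_\g .$$
Equivalently, the Hilbert series of $Y(\g)$ satisfies $H(1/t)=-t^{\,c(\g)-\deg p_\g}H(t)$.
\end{itemize}

\st{Proof.} (1) and (2) follow from Lemma 3, Corollary 7 and Theorem 10.

(3) Let $n=\dim\g$. The differentials of the invariants lie in the kernel of the structure matrix. They span this three-dimensional kernel over the quotient field, because $d(\g)=3$. So the coefficients of the form $\pi^*\eta$ of Lemma 4 are Pl\"ucker coordinates of the kernel, and by that lemma they have no common factor.

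For a skew matrix of rank $n-3$, the principal Pfaffians of size $n-3$ are also, up to sign, Pl\"ucker coordinates of the kernel. After division by $p_\g$ they have no common factor and have degree $(n-3)/2-\deg p_\g$. The two systems of coordinates therefore agree up to a scalar, and
$$-a(Y(\g))=3+(n-3)/2-\deg p_\g=c(\g)-\deg p_\g .$$
The last assertion is the functional equation of a Gorenstein graded algebra [BH, 4.4.6]. \qed

\medskip
If $Y(\g)$ is polynomial, (3) is the sum rule of [OV] and [JS], whose proofs also rest on a comparison of Jacobians with Pfaffians. The next result reduces the computation of $Sy(\g)$ to finitely many degrees.

\st{Corollary 12.} Let $d(\g)=3$. Let $f_1,f_2,h\in Sy(\g)$ be algebraically independent and homogeneous of degrees $d_1,d_2,d_3$, with $f_1,f_2$ coprime. Then $Sy(\g)$ is generated in degrees at most $d_1d_2d_3+d_1+d_2$.

\st{Proof.} In the proof of Theorem 6 we may take the $h_i$ linear. Then $S(\g)/\p$ is a polynomial algebra in two variables, free of rank $d_1d_2$ over $k[f_1,f_2]$. Let $\chi$ be the characteristic polynomial of multiplication by $h$ on this module. Then $\chi(h)$ is a nonzero element of $\p\cap Sy(\g)$ of degree $d_1d_2d_3$. Hence $\deg f\le d_1d_2d_3$.

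By Theorem 10, $Sy(\g)$ is free over $k[f_1,f_2,f]$. The top degree of a homogeneous basis is $d_1+d_2+\deg f+a(Sy(\g))$, and the last term is negative. \qed

\st{Theorem 13.} Let $\g$ be solvable with $d(\g)=3$, for instance nilpotent of index three. Then $Sy(\g)$ is a complete intersection. It has homogeneous generators $z,f_0,\dots,f_s$, with $\deg z=1$, and defining relations
$$zf_{i+1}=f_i^{m_i}-\lambda_iM_i\qquad(1\le i<s),$$
where $m_i\ge1$, $\lambda_i\in k$, and $M_i$ is a monomial in $f_0,\dots,f_{i-1}$.

\st{Proof.} Put $A=Sy(\g)$ and $B=S(\g)$. By Lemma 3, $A=B^U$ for a unipotent linear group $U$. Choose a basis $x_1,\dots,x_n$ of $\g$ such that every $\delta\in\operatorname{Lie}U$ maps each $x_j$ into the span of $x_1,\dots,x_{j-1}$. Then $z=x_1$ lies in $A$.

\st{Step 1.} There are homogeneous $f_0,f_1\in A_+$, not divisible by $z$, with $A[z^{-1}]=k[z,z^{-1},f_0,f_1]$.

\medskip
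Let $j$ be minimal such that $A\cap k[x_1,\dots,x_j]\ne k[z]$. This algebra contains a homogeneous element $bx_j^m+b'x_j^{m-1}+\cdots$ with $m\ge1$, $b\ne0$ and coefficients in $k[x_1,\dots,x_{j-1}]$. Applying $\delta$ and comparing the two highest coefficients shows that $b$ and $mbx_j+b'$ are invariant. By minimality, $b$ is a scalar multiple of a power of $z$.

Let $B'=k[x_2/z,\dots,x_n/z]$ and $A'=(B')^U$, so that $A[z^{-1}]=A'[z,z^{-1}]$. Dividing $mbx_j+b'$ by a power of $z$ gives an element $F\in A'$ that can replace $x_j/z$ as a variable of $B'$. The algebra $A'$ is factorially closed of transcendence degree two. By Theorem 5, applied over $k[F]$, we get $A'=k[F,G]$ for some $G$. Homogenizing $F$ and $G$ yields $f_0$ and $f_1$.

\st{Step 2.} We construct subalgebras $A_i=k[z,f_0,\dots,f_i]$ of $A$, $i\ge1$, presented by the first $i-1$ relations of the statement, with the following property:

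\begin{quote}
$A_i/zA_i$ is a polynomial ring $C[T]$ in the class $T$ of $f_i$. Here $C$ is a one-dimensional graded domain, generated by the classes of $f_0,\dots,f_{i-1}$, which maps injectively to $B/zB$.
\end{quote}

The polynomial algebra $A_1$ has this property. Suppose that $A_i$ has been constructed, and put $e=\deg f_i$. The element $z$ is prime in $A_i$ and $A_i[z^{-1}]=k[z,z^{-1},f_0,f_1]$, so $A_i$ is factorial by Nagata's lemma. It is regular at $uB\cap A_i$ for each prime element $u$ of $B$. This is clear if $u$ is not a multiple of $z$. For $u=z$, the local ring modulo $z$ is a localization of $Q(C)[T]$, where $Q(C)$ is the quotient field of $C$, and hence is regular. So Lemma 4 gives
$$a(C)-e-1=a(A_i)\le-3. \eqno(\ast\ast)$$

Inverting the nonzero homogeneous elements of $C$ gives a Laurent ring $k[t,t^{-1}]$, and $H^1_{C_+}(C)=k[t,t^{-1}]/C$. Thus $C$ contains every power of $t$ of degree greater than $a(C)$. By $(\ast\ast)$ it contains every power of $t$ of degree at least $e$.

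Let $\q$ be the kernel of $C[T]\to B/zB$. If $\q=0$, then $zB\cap A_i=zA_i$. Together with $A\subset A_i[z^{-1}]$ this gives $A=A_i$, and we stop.

Otherwise $\q$ is a nonzero homogeneous prime with $\q\cap C=0$. In $k[t,t^{-1}][T]$ it is generated by a polynomial $\bar\varphi$, which is either $T$ or a homogeneous binomial $T^m-\lambda t^l$. In the second case $t^l$ has degree $me\ge e$. So it lies in $C$, and it is a scalar multiple of a monomial in the classes of $f_0,\dots,f_{i-1}$. In both cases $\bar\varphi$ is a monic element of $C[T]$, and division with remainder shows that $\q=\bar\varphi\,C[T]$.

Lift $\bar\varphi$ to $\varphi=f_i^{m_i}-\lambda_iM_i\in A_i$, with $\lambda_i=0$ in the first case. Then $z$ divides $\varphi$ in $B$ but not in $A_i$. So $f_{i+1}=\varphi/z$ lies in $A$ and has positive degree. As $z,\varphi$ is a regular sequence in $A_i$,
$$A_{i+1}=A_i[f_{i+1}]\cong A_i[T']/(zT'-\varphi),\qquad A_{i+1}/zA_{i+1}\cong(C[T]/\q)[T'].$$
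Thus $A_{i+1}$ has the required property. Finally $a(A_{i+1})=a(A_i)+1$, so $(\ast\ast)$ forces the process to stop. \qed

\medskip
Repeated division by $z$ is the familiar procedure of van den Essen [Es], and of the proof of [O, Theorem 45]. What makes it work here is the inequality $(\ast\ast)$, which plays the role of the semigroup conditions of Abhyankar and Moh [AM].

\st{Example 14.} Let $\g$ have basis $x_1,\dots,x_5$ and nonzero brackets $[x_1,x_i]=x_{i+1}$ for $i=2,3,4$. Then $i(\g)=3$, $c(\g)=4$ and $p_\g=1$. Take
$$z=x_5,\qquad f_0=x_4^2-2x_3x_5,\qquad f_1=x_4^3-3x_3x_4x_5+3x_2x_5^2 .$$
The procedure gives $zf_2=f_1^2-f_0^3$ and $zf_3=f_2$. It then stops, since $f_3\equiv3x_4^2(2x_2x_4-x_3^2)$ modulo $z$. We recover the classical hypersurface $Y(\g)=k[z,f_0,f_1,f_3]$ with $z^2f_3=f_1^2-f_0^3$. Theorem 11(3) reads $1+2+3+4-6=4$.

\st{Remark 15.} Ooms asked whether $Y(\g)$ is polynomial when $\g$ is nilpotent and $i(\g)\le\dim Z(\g)+1$ [O, Question 48]. It is, because $Y(\g)$ is then either $S(Z(\g))$ or of transcendence degree one over it, and Theorem 5 applies. So a nilpotent Lie algebra of index three can have a non-polynomial Poisson center only if $\dim Z(\g)=1$.

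\section*{5. Counterexamples}

We use the following well known device.

\st{Lemma 16.} Let $\h\subset\mathfrak{gl}(W)$ be a Lie algebra with basis $a_1,\dots,a_r$, and let $w_1,\dots,w_m$ be a basis of $W$. Assume that the matrix $(a_iw_j)$ has rank $r$ over the quotient field of $S(W)$. Then the semi-direct product $\g=\h\ltimes W$, with $W$ abelian, satisfies $i(\g)=m-r$ and $Y(\g)=S(W)^\h$.

\st{Proof.} The structure matrix has a zero block on $W\times W$, so its rank is $2r$. If $F\in Y(\g)$, then $0=\{F,w_j\}=\sum_i(a_iw_j)\,\partial F/\partial a_i$ for all $j$. Hence all $\partial F/\partial a_i$ vanish and $F\in S(W)$. \qed

\st{Theorem 17.} For each $d\ge4$ there is a nilpotent Lie algebra of index $d$ and dimension $d+18$ whose null cone has codimension $d-2$ and whose Poisson center is not finitely generated.

\st{Proof.} Daigle and Freudenburg [DF] proved that the kernel of the derivation
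$$\Delta=x^3\partial_s+s\,\partial_t+t\,\partial_u+x^2\partial_v$$
of $k[x,s,t,u,v]$ is not finitely generated. We realize this kernel as a Poisson center. The idea of making such a derivation linear by adding a group of translations is due to A'Campo-Neuen [AC] and is also used in [F1]. Here we have to do it without raising the transcendence degree.

Let $W$ be the $13$-dimensional space with ordered basis
$$x,\ y,\ s_2,s_1,s_0,\ t_2,t_1,t_0,\ u_2,u_1,u_0,\ v_1,v_0 .$$
Let the letter $r$ run through $s,t,u$. Consider the following nine derivations of $S(W)$:
\begin{align*}
T_{r,1}&=y\,\partial_{r_0}-x\,\partial_{r_1},\qquad
T_{r,2}=y\,\partial_{r_1}-x\,\partial_{r_2},\qquad
T_v=y\,\partial_{v_0}-x\,\partial_{v_1},\\
E&=x\,\partial_y-\sum_r\,(r_1\partial_{r_0}+2r_2\partial_{r_1})-v_1\partial_{v_0},\\
D&=x\,\partial_{s_0}+x\,\partial_{v_0}+\sum_{i=0}^2\,(s_i\partial_{t_i}+t_i\partial_{u_i}).
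\end{align*}
They act on $W$ by strictly triangular matrices. Their nonzero brackets are
$$[E,T_{r,2}]=T_{r,1},\qquad[D,T_{s,i}]=-T_{t,i},\qquad[D,T_{t,i}]=-T_{u,i}\qquad(i=1,2).$$
So they span a Lie algebra $\h$, and $\g=\h\ltimes W$ is nilpotent of dimension $22$. Now define elements $s,t,u,v$ of $S(W)$ by
$$r=x^2r_0+xy\,r_1+y^2r_2\quad(r=s,t,u),\qquad v=xv_0+yv_1 .$$
They are annihilated by $E$ and by all the $T$'s, while
$$Dx=0,\qquad Ds=x^3,\qquad Dt=s,\qquad Du=t,\qquad Dv=x^2 .$$

After inverting $x$ we may use $s,t,u,v$ as variables in place of $s_0,t_0,u_0,v_0$. In these variables
$$T_{r,1}=-x\,\partial_{r_1},\qquad T_{r,2}=y\,\partial_{r_1}-x\,\partial_{r_2},\qquad T_v=-x\,\partial_{v_1}.$$
Their common kernel in $S(W)[x^{-1}]$ is $k[x,x^{-1},y,s,t,u,v]$, on which $E$ acts as $x\,\partial_y$. Hence the common kernel of $E$ and the $T$'s is $k[x,x^{-1},s,t,u,v]$. Since $Ds\ne0$, this also shows that the nine derivations are linearly independent over the quotient field of $S(W)$.

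Modulo $x$, the elements $s,t,u,v$ become $y^2s_2,\ y^2t_2,\ y^2u_2,\ yv_1$. These are algebraically independent. Therefore
$$S(W)\cap k[x,x^{-1},s,t,u,v]=k[x,s,t,u,v],$$
and $D$ acts on this algebra as $\Delta$. By Lemma 16, $i(\g)=13-9=4$ and $Y(\g)\cong\ker\Delta$.

The null cone of $\g$ has codimension at least two, as in the proof of Corollary 7. By Corollary 9 the codimension is exactly two. For general $d$, take the direct product of $\g$ with an abelian Lie algebra of dimension $d-4$. \qed

\medskip
In Theorem 11 one cannot replace $i(\g_\Lambda)$ by $i(\g)$, as the following combination of examples of Zariski and Nagata shows.

\st{Example 18.} Choose twelve points $P_i$ on a smooth plane cubic $C$, no three collinear, such that $\mathcal O_C(4)(-\sum P_i)$ has infinite order. Let $X$ be the blow-up of the plane at these points, with line class $H$ and exceptional curves $E_i$. Put $L=4H-\sum E_i$. The algebra $R=\bigoplus_{m\ge0}H^0(X,mL)$ has transcendence degree three and is not finitely generated [La, 2.3.A].

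Represent the $P_i$ by vectors in $k^3$. The group $U=\{\tau\in k^{12}\mid\sum\tau_iP_i=0\}$ acts on $S(W)=k[x_1,\dots,x_{12},y_1,\dots,y_{12}]$ by $x_i\mapsto x_i$, $y_i\mapsto y_i+\tau_ix_i$. By [Na], [Mu], $S(W)^U$ is the Cox ring of $X$, graded by
$$\deg x_i=E_i,\qquad\deg y_i=H-\sum_{j\ne i}E_j .$$
The torus $\operatorname{Hom}(\Pic X,k^*)$ acts on $W$ and normalizes $U$. Let $T$ be the kernel of its primitive character $L$. Then $S(W)^{TU}=R$.

The group $U$ acts freely where all $x_i\neq0$, and $T$ acts faithfully on the Cox ring. So the general orbits of $TU$ have dimension $9+12=\dim TU$. Lemma 16 yields a solvable Lie algebra $\g$ of index three with $Y(\g)\cong R$.

\section*{6. Hilbert's fourteenth problem}

\st{Theorem 19.} Let $G$ be a subgroup of $GL(V)$, and let $H$ be the identity component of its Zariski closure. Then $k[V]^G$ is finitely generated in each of the following cases:
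\begin{itemize}
\item[(1)] the group $H_1$ of 2.2 has an orbit of codimension at most three in $V$;
\item[(2)] $\dim V\le5$.
\end{itemize}
If $G$ is closed, connected and without nontrivial characters, then in case (1) the algebra $k[V]^G$ is Gorenstein.

\st{Proof.} We may assume that $G$ is closed. By Hilbert's theorem on reductive groups, it suffices to find a closed normal subgroup $N$ such that $G/N$ is reductive and $k[V]^N$ is finitely generated.

(1) Take $N=H_1$. The algebra $k[V]^N$ is graded and factorially closed, of transcendence degree at most three. Corollary 7 applies. If $G=H_1$, so does Theorem 10.

(2) Take for $N$ the unipotent radical, which we may assume to be nontrivial. By Corollary 7 we may also assume that $k[V]^N$ has transcendence degree at least four. Choose a nonzero $\delta\in\operatorname{Lie}N$. Its kernel in $k[V]$ contains $k[V]^N$ and has transcendence degree $\dim V-1\le4$. By Lemma 2(3) the two algebras coincide. The kernel of $\delta$ is finitely generated by Weitzenb\"ock's theorem [We]. \qed

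\st{Theorem 20.} Let $\delta$ be a locally nilpotent derivation of $k[x_1,\dots,x_4]$ that is homogeneous, of any degree, for some positive weights of the variables. Then $\ker\delta$ is finitely generated and Gorenstein.

\st{Proof.} Let $\delta\neq0$. Its kernel is graded. It is the algebra of invariants of an action of the additive group, so it is factorially closed, and it has transcendence degree three [F2, Chapter 1]. Apply Corollary 7 and Theorem 10. \qed

\medskip
Without a grading on $A$ we have the following.

\st{Corollary 21.} Let $A$ be a factorially closed subalgebra of $B=k[x_1,\dots,x_n]$ of transcendence degree $d$. Suppose that, for some positive weights $w_i$, the leading forms of the nonconstant elements of $A$ have a common zero set of codimension at least $d-1$. Then $A$ is finitely generated.

In particular, a locally nilpotent derivation of $k[x_1,\dots,x_4]$ has finitely generated kernel if the leading forms of the nonconstant elements of its kernel have no common factor.

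\st{Proof.} Adjoin a variable $x_0$ of weight one. Let $A'$ be the copy of $A$ in $B'=k[x_1/x_0^{w_1},\dots,x_n/x_0^{w_n}]$.

The algebra $A'[x_0,x_0^{-1}]$ is factorially closed in $B'[x_0,x_0^{-1}]$. Indeed, if $uv$ is a nonzero element of the former, then $u$ specializes to an element of $A'$ for all but finitely many values of $x_0$. So its coefficients lie in $A'$, and likewise for $v$.

Hence $\tilde A=B[x_0]\cap A'[x_0,x_0^{-1}]$ is a graded, factorially closed subalgebra of $B[x_0]$ of transcendence degree $d+1$. It contains $x_0$ and the homogenizations of the elements of $A$, so its null cone has codimension at least $d$. By Theorem 6 it is finitely generated. Setting $x_0=1$ maps $\tilde A$ onto $A$. \qed

\end{document}
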